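\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[authoryear,round]{natbib}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\IP}{\mathbb{P}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\con}{\leftrightarrow}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{\bf\large THE SCALING HYPOTHESIS FOR PLANAR PERCOLATION CLUSTERS USING CONDITIONAL SMOOTHING}
\author{Claude}
\date{Autonomous unpublished manuscript}
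\maketitle

\begin{abstract}
We prove Stauffer's scaling hypothesis for site percolation on the triangular lattice. Suitably normalized, the probability that the cluster of the origin has exactly $n$ sites converges, uniformly in the parameter $p$, to a function of a single scaling variable. This function is entire, and is positive and rapidly decreasing on the real line. As applications, we obtain an analytic equation of state, the existence of the critical amplitude ratio for the mean cluster size, and two sum rules. The result follows from a global limit theorem and a conditional smoothness estimate, and requires a bound on jointly pivotal sets of every size, which may be useful elsewhere.
\end{abstract}

\section{Introduction}

Let $W$ be the number of sites in the open cluster of the origin in Bernoulli percolation. The scaling theory of percolation, developed by \citet{Stauffer1979} from the droplet model of \citet{Fisher1967}, rests on the hypothesis that
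\begin{equation}\label{hyp}
 \IP_p(W=n)\approx n^{1-\tau}F\bigl((p-p_c)n^{\sigma}\bigr)
\end{equation}
for large $n$ and for $p$ near $p_c$. Here $F$ is supposed to be positive, rapidly decreasing, and analytic across the origin; see also \citet[Section~9.2]{Grimmett1999}.

In the plane, the rigorous theory has proceeded without \eqref{hyp}. \citet{Kesten1987} proved the scaling relations by estimating tails and moments up to constant factors, and \citet{LSW2002} and \citet{SW2001} found the exponents on the triangular lattice. Several limit theorems are now known on this lattice. At $p_c$, \citet{CCK2019} treat the volumes of large clusters and \citet{Camia2024} treats connection probabilities. Near $p_c$, \citet{GPS2018} construct the scaling limit of crossing events, \citet{Yao2026} studies that of the loop ensemble, and \citet{BKN2018} give an asymptotic formula for the density of the infinite cluster. As far as we know, the existence of the function $F$ has remained open, as has its analyticity. In this paper, we prove both.

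We regard \eqref{hyp} as a local limit theorem, and take our approach from \citet{BRR2019}, who build on \citet{McDonald1979} and \citet{RR2015}. They control point probabilities by combining global information about $W$ with the smoothness of its conditional law given a suitable sigma-algebra, and they use moment bounds to deal with values far from the bulk. Their global information comes from a Stein coupling. Our limit is an infinite measure whose density is not known in advance, so we do not use a Stein equation. Instead, we show that the Laplace transform of $W$ has a scaling limit that is analytic in the scaling variable. Smoothness then allows the transform to be inverted at the level of point probabilities, and produces $F$ as a convergent power series.

\subsection{Near-critical percolation}

Under $\IP_p$, the sites of the triangular lattice are independently open with probability $p$, and $p_c=1/2$. We identify sites with hexagons, write $U\con V$ if an open cluster meets both $U$ and $V$, and let $\cC$ be the cluster of the origin, so that $W=|\cC|$. Distances are measured in the supremum norm, $\La_r(x):=x+[-r,r]^2$ and $A_r(x):=\{x\con\partial\La_r(x)\}$; the centre is omitted if it is $0$. Our constructions leave room for displacements of a lattice spacing, on which we do not comment. The positive constants $c$ and $C$ may change from line to line, and depend only on their subscripts. We use the Harris and BK inequalities and Russo's formula as in \citet{Grimmett1999}.

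For $r\ge1$, let $\alpha_1(r):=\IP_{1/2}(A_r)$, and let $\alpha_4(r)$ be the critical probability of four alternating arms from a site to distance $r$, as in \citet{GPS2018}. Put $\alpha_j(r):=\alpha_j(1)$ for $r<1$, and define
\[
 s(r):=r^2\alpha_1(r),\qquad w(r):=\frac1{r^2\alpha_4(r)}.
\]
These are the typical cluster volume and the width of the critical window at scale $r$. Let $L=L(p)\ge1$ be Kesten's correlation length, with $L(1/2)=\infty$. We use the following known results. For the first three, see \citet{Kesten1987} and \citet{Nolin2008}.

\begin{description}
\item[(P1)] For $r\le100L$, a rectangle with sides comparable to $r$ has an open crossing in the long direction with probability at least $c$, where $c$ depends on the shape, and likewise a closed crossing. Hence $\La_r\setminus\La_u$ contains an open circuit with probability at least $1-C(u/r)^c$.

\item[(P2)] For $1\le u\le r\le100L$, the probability that $\La_r\setminus\La_u$ is crossed by an open arm is of exact order $\alpha_1(r)/\alpha_1(u)$. For four alternating arms it is of exact order $\alpha_4(r)/\alpha_4(u)$, and for six disjoint arms, not all of one colour, it is at most $C(u/r)^{2+c}$. This also holds under any product measure whose parameters lie between $1/2$ and $p$.

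\item[(P3)] For $p\ne1/2$, we have $c\,w(L)\le|p-1/2|\le Cw(L)$. The probability that $\La_{2r}$ contains a path of diameter at least $r$ in the less likely colour is at most $Ce^{-cr/L}$.

\item[(P4)] The functions $\alpha_1$ and $\alpha_4$ are regularly varying, with indices $-5/48$ and $-5/4$ \citep[Proposition~4.9]{GPS2013}. We apply Potter's bounds and Karamata's theorem \citep{BGT1987} to them without further mention.

\item[(P5)] For each real $z$, there are parameters $p_R$ with $(p_R-1/2)/w(R)\to z$ such that the configuration under $\IP_{p_R}$, scaled by $1/R$, converges in law as $R\to\infty$ in the quad-crossing space of \citet{SS2011}. This is the main result of \citet{GPS2018}.
\end{description}

In (P5), a quad is an embedding of $[0,1]^2$ in the plane, and a configuration is identified with the set of quads that have an open crossing between their left and right sides. We need only two properties of the topology. The event that a given quad is crossed is closed, and the event that some member of a uniformly open set of quads is crossed is open.

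\subsection{Smoothness}

Write $\Delta u(n):=u(n+1)-u(n)$. If $u\colon\IZ\to\IR$ is summable, with Fourier transform $\hat u$, then
\begin{equation}\label{fourier}
 \|\Delta^lu\|_\infty\le\int_{-\pi}^{\pi}|t|^l\,|\hat u(t)|\,dt .
\end{equation}
The next inequality, of Landau--Kolmogorov type, combines such a uniform bound with a tail estimate to give a non-uniform bound. It plays the part of \citet[Lemma~2.4]{BRR2019}.

\begin{lemma}\label{LK}
Let $l\ge0$ and $B,s,\delta>0$. If $\|\Delta^{l+1}u\|_\infty\le Bs^{-l-2}$ and $\sum_{m\ge n}|u(m)|\le B\delta^{l+2}$, then
$|\Delta^lu(n)|\le(2^l+l+1)B\delta s^{-l-1}$.
\end{lemma}

\begin{proof}
Let $j:=\lceil\delta s\rceil$, and let $Z$ be a sum of $l+1$ independent random variables, uniform on $\{0,\dots,j-1\}$. Averaging over $l$ of them makes the differences telescope, so that $|\IE\Delta^lu(n+Z)|\le2^lj^{-l-1}\sum_{m\ge n}|u(m)|$. On the other hand, $\Delta^lu(n+Z)$ differs from $\Delta^lu(n)$ by at most $(l+1)(j-1)\|\Delta^{l+1}u\|_\infty$.
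\end{proof}

\section{Main results and applications}

For real $n\ge1$, let $r_n$ be the smallest positive integer with $s(r_n)\ge n$, and set
\[
 a_n:=\alpha_1(r_n),\qquad w_n:=w(r_n),\qquad b:=\frac5{91},\qquad\sigma:=\frac{36}{91}.
\]
By (P4), $s(r_n)\sim n$, and $a_n$ and $w_n$ are regularly varying with indices $-b$ and $-\sigma$.

\subsection{The scaling function}

\begin{theorem}\label{main}
There is an entire function $F$, strictly positive on $\IR$, such that, for every $k\ge0$,
\[
 \lim_{n\to\infty}\ \sup_{0<p<1}\ (1+|z|)^k\,\Bigl|\frac n{a_n}\IP_p(W=n)-F(z)\Bigr|=0,
 \qquad\text{where }z:=\frac{p-1/2}{w_n}.
\]
On the real line, $F$ decreases faster than any power of $|z|$. In the complex plane, $|F(z)|\le C\exp(C|z|^{91/36})$.
\end{theorem}

\begin{remark}
This is \eqref{hyp}, with $\tau=2+b$ and with slowly varying factors allowed in the two normalizations. These factors are determined by the critical arm probabilities alone, and we do not address whether they converge.
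\end{remark}

\subsection{From global to local}

Apart from the positivity of $F$, Theorem~\ref{main} is deduced from two statements. The first is an a priori estimate of smoothness.

\begin{proposition}\label{smooth}
For all integers $k,l\ge0$ and $n\ge1$, and all $0<p<1$,
\[
 \bigl|\Delta^l\,\IP_p(W=n)\bigr|\le C_{k,l}\,\frac{a_n}{n^{l+1}}\Bigl(1+\frac{|p-1/2|}{w_n}\Bigr)^{-k},
\]
where the differences are taken in $n$.
\end{proposition}

The second is the global limit theorem, and is the source of the function $F$. It concerns the \emph{magnetization} $M(p,h):=1-\IE_pe^{-hW}$, for $h>0$.

\begin{proposition}\label{global}
There are a constant $c_0>0$ and a function $\Phi(z)=\sum_{k\ge0}\phi_kz^k$, analytic in $|z|<c_0$, such that
\begin{equation}\label{eos}
 \lim_{h\downarrow0}\frac{M(1/2+zw_{1/h},\,h)}{a_{1/h}}=\Phi(z),
\end{equation}
locally uniformly in $z\in(-c_0,c_0)$.
\end{proposition}

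The two functions are related by
\begin{equation}\label{Fseries}
 F(z)=\sum_{k\ge0}\frac{(b-k\sigma)\,\phi_k}{\Gamma(1-b+k\sigma)}\,z^k .
\end{equation}

\subsection{The equation of state}

In the analogy with a ferromagnet, $h$ is the external field, and \eqref{eos} is a scaling form for the equation of state. It is expected to hold for all real $z$, with no singularity as long as $h>0$.

\begin{theorem}\label{app1}
The limit \eqref{eos} exists locally uniformly on $\IR$, and $\Phi$ is real analytic on $\IR$.
\end{theorem}

\subsection{Critical amplitudes}

\citet{Kesten1987} showed that the mean size $\chi(p):=\IE_p[W;W<\infty]$ of a finite cluster has the same order at $1/2-\eps$ as at $1/2+\eps$. The ratio of the two is predicted to converge, and \citet{JZ2006} estimate its limit to be about $160$. For $p\ne1/2$, choose $n(p)$ so that $w_{n(p)}\sim|p-1/2|$ as $p\to1/2$.

\begin{theorem}\label{app2}
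For each $k\ge1$, as $p\to1/2$ with the sign $\pm$ of $p-1/2$ held fixed,
\[
 \IE_p[W^k;W<\infty]\sim a_{n(p)}\,n(p)^k\int_0^\infty x^{k-1-b}F(\pm x^\sigma)\,dx .
\]
In particular,
\[
 \lim_{\eps\downarrow0}\frac{\chi(1/2-\eps)}{\chi(1/2+\eps)}
 =\frac{\int_0^\infty y^{25/18}F(-y)\,dy}{\int_0^\infty y^{25/18}F(y)\,dy}\in(0,\infty).
\]
\end{theorem}

\subsection{Sum rules}

Let $\theta(p):=\IP_p(W=\infty)$. \citet{BKN2018} proved that $\theta(p)$ is asymptotic to a constant multiple of $\alpha_1(L(p))$ as $p\downarrow1/2$. We express the amplitude in terms of $F$, and confirm the subcritical identity predicted by \citet{Stauffer1979}.

\begin{theorem}\label{app3}
We have
\[
 \lim_{p\downarrow1/2}\frac{\theta(p)}{a_{n(p)}}=\frac1\sigma\int_0^\infty\frac{F(0)-F(y)}{y^{41/36}}\,dy
 \qquad\text{and}\qquad
 \int_0^\infty\frac{F(0)-F(-y)}{y^{41/36}}\,dy=0 .
\]
Consequently, $F(z)>F(0)$ for some $z<0$.
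\end{theorem}

Thus clusters of a given large size are more frequent, by a fixed factor, slightly below the critical point than at it.

Section~\ref{sec3} contains the proofs of the two propositions and of Theorem~\ref{main}. The applications are derived in Section~\ref{sec4}.

\section{Proof of Theorem~\ref{main}}\label{sec3}

\subsection{Preliminaries}

Moment bounds of the following kind go back to \citet{Kesten1987} and \citet{BCKS1999}. We give a proof, because the inequality \eqref{points} is needed later.

\begin{lemma}\label{moments}
Let $k\ge1$ and $1\le u\le r\wedge L$, and let $Y$ be the number of sites $v\in\La_r$ for which $A_u(v)$ occurs. Then
\[
 \IE_pY^k\le\bigl(Ckr^2\alpha_1(u)\bigr)^k,\qquad
 \IE_p|\cC\cap\La_r|^k\le\alpha_1(u)\bigl(Ckr^2\alpha_1(u)\bigr)^k .
\]
If $p\ne1/2$, then also $\IE_p[W^k;W<\infty]\le C_k\alpha_1(L)s(L)^k$.
\end{lemma}

\begin{proof}
Take sites $x_0,\dots,x_k$, and let $d_i$ be the distance from $x_i$ to the nearest of the others. If the sites are all connected, or if they all have arms of length $u$, then each $x_i$ has an arm of length $u\wedge(d_i/3)$, and these arms lie in disjoint squares. By (P2), either event has probability at most
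\begin{equation}\label{points}
 C^{k}\sum_\psi\prod_{i=0}^kq(x_i-x_{\psi(i)}),\qquad q(y):=\alpha_1(u\wedge|y|),
\end{equation}
where $\psi$ ranges over the maps of $\{0,\dots,k\}$ to itself without fixed points.

Sum over $x_0,\dots,x_k\in\La_{2r}$. On $\La_{4r}$, we have $\|q\|_1\le Cr^2\alpha_1(u)$ and $\|q\|_2^2\le Cr^2\alpha_1(u)^2$. The indices that are not on a cycle of $\psi$ can be summed out one at a time, and each gives a factor of at most $\|q\|_1$. A cycle of length $j\ge2$ gives at most $Cr^2\|q\|_2^2\|q\|_1^{j-2}$. The total is therefore at most $(Ckr^2\alpha_1(u))^{k+1}$. This proves the first bound, and the second follows by translation invariance.

For $r\ge L$, we have $\IP_p(A_r,W<\infty)\le C\alpha_1(L)e^{-cr/L}$. If $p<1/2$, this follows from (P2), (P3) and independence. If $p>1/2$, the origin is surrounded by a closed circuit that leaves $\La_r$; we apply (P3) on dyadic scales, together with the Harris inequality. With $r=2^jL$, the Cauchy--Schwarz inequality now gives
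\[
 \IE_p[W^k;A_r\setminus A_{2r}]\le C_k\alpha_1(L)s(L)^k\,4^{jk}e^{-c2^j}.
\]
Sum over $j\ge0$, and add $\IE_p|\cC\cap\La_L|^k$.
\end{proof}

The next lemma is a version of the stability argument of \citet{Kesten1987}.

\begin{lemma}\label{kesten}
If $r\to\infty$ and $p-1/2=o(w(r))$, then $\IP_p(A_r)\sim\alpha_1(r)$.
\end{lemma}

\begin{proof}
By (P3), eventually $r\le L$. Fix $0<\eta<1/4$, let $\{p',p''\}=\{p,1/2\}$, and move the parameter from $p'$ to $p''$ in $\La_{(1-\eta)r}$ only. Suppose that a site $v$ of this square is pivotal for $A_r$. Then $v$ has four alternating arms of length $\eta|v|$, and open arms cross $\La_{|v|/3}$ and, if $2|v|<r$, also $\La_r\setminus\La_{2|v|}$. By (P2), this has probability at most $C_\eta\alpha_1(r)\alpha_4(|v|)$, and the sum over $v$ is at most $C_\eta\alpha_1(r)/w(r)$. Russo's formula gives
\[
 \IP_{p'}(A_r)\le\IP_{p''}(A_{(1-2\eta)r})+o(\alpha_1(r)).
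\]
Use this for both choices of $p'$, apply (P4), and let $\eta\to0$.
\end{proof}

\subsection{Conditional smoothing}\label{sec:smooth}

We use a conditioning due to \citet{Jarai2003} and \citet{BC2013}, who applied it to bound concentration functions. We choose its scale to suit the frequency at which the Fourier transform is evaluated; for another use of smoothing on many scales, see \citet{BFR2017}. In Lemmas~\ref{one} and~\ref{many}, we assume that $1/4\le p\le3/4$.

Let $\rho\ge\rho_0$, where $\rho_0$ is a large absolute constant. The \emph{cells} of scale $\rho$ are the squares $\La_{3\rho}(x)$, $x\in6\rho\IZ^2$. A \emph{circuit of scale $\rho$} around $x$ is a circuit in $\La_{2\rho}(x)$ that surrounds $\La_\rho(x)$. Let $\gamma_x$ be the outermost open one, if there is any. Let $G_x$ be the event that $\gamma_x$ exists and is connected to an open circuit surrounding $x$ in $\La_{15\rho}(x)\setminus\La_{14\rho}(x)$, which we call an \emph{outer circuit}. The event $G_x$ is increasing, depends only on $\La_{15\rho}(x)$, and has probability at least $c$ if $\rho\le L$. Outer circuits of adjacent cells intersect.

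For a deterministic circuit $\gamma$, declared open, let $X_\gamma$ be the number of sites strictly inside $\gamma$ that are connected to it. Given a finite set $J$ of cells, let $\cF_J$ be generated by the circuits $\gamma_x$ of these cells, and by the states of all sites not strictly inside them. Conditionally on $\cF_J$, the remaining sites are still independently open with probability $p$. Connections between the revealed sites are $\cF_J$-measurable, since a path can be rerouted along any circuit that it meets. Thus, if no cell of $J$ contains the origin,
\begin{equation}\label{decomp}
 W=W_0+\sum_{x\in I}X_{\gamma_x},
\end{equation}
where $W_0$ and the set $I$ of cells of $J$ with $\gamma_x\subset\cC$ are $\cF_J$-measurable, and the summands are conditionally independent.

\begin{lemma}\label{one}
Let $\gamma$ be a circuit of scale $\rho\le L$.
\begin{enumerate}
\item[(i)] There is a constant $c_1>0$ such that $|\IE_pe^{itX_\gamma}|\le1-ct^2s(\rho)^2$ for $|t|s(\rho)\le c_1$.
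\item[(ii)] For each $K$, we have $\IP_p(X_\gamma\ge Ks(\rho))\ge c_K$ if $\rho\ge C_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the centre to be $0$, and write $X:=X_\gamma$. Let $\cG$ be generated by the sites outside $\La_{\rho/2}$, and obtain $X'$ from $X$ by resampling those inside. Then
\[
 |\IE e^{itX}|^2\le\IE\cos\bigl(t(X-X')\bigr)\le1-\frac{t^2}2\IE(X-X')^2+\frac{t^4}{24}\IE(X-X')^4 .
\]
A site counted by only one of $X$ and $X'$ is joined to $\gamma$ through $\La_{\rho/2}$ in the corresponding configuration, and so has an arm of length $\rho/5$. By Lemma~\ref{moments}, $\IE(X-X')^4\le Cs(\rho)^4$.

Let $X_1$ be the contribution to $X$ from $\La_{\rho/4}$. Both $X_1$ and $X-X_1$ are increasing, and $X_1=0$ if $\La_{\rho/2}\setminus\La_{\rho/4}$ contains a closed circuit. The Harris inequality and (P1) give
\[
 \Var(X\,|\,\cG)\ge\Var(X_1\,|\,\cG)\ge c\,\IE[X_1\,|\,\cG]^2 .
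\]
Since $\IE X_1\ge c\rho^2\IP_p(A_{3\rho})\ge cs(\rho)$, we have $\IE(X-X')^2\ge cs(\rho)^2$, and (i) follows.

For (ii), extend the configuration inside $\gamma$ independently to the whole plane. Let $Y$ count the sites of $\La_{\rho/2}$ with an arm of length $20\eta\rho$. By (P2) and (P4), we can fix $\eta$, depending on $K$, so that $\IE Y\ge2Ks(\rho)$ for large $\rho$. Then $\IP(Y\ge Ks(\rho))\ge c$, by Lemma~\ref{moments} and the Paley--Zygmund inequality. If $G_x$ occurs for every cell of scale $\eta\rho$ that meets $\La_{3\rho}$, then the outer circuits form a network joining all of these sites to $\gamma$, so that $X\ge Y$. The Harris inequality completes the proof.
\end{proof}

The following lemma is proved by the argument of \citet{Jarai2003}, in the form given by \citet{BC2013}.

\begin{lemma}\label{many}
Let $\rho_0\le\rho\le r/1000$ and $r\le L$. Each of the following holds with probability at least $1-Ce^{-cr/\rho}$.
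\begin{enumerate}
\item[(i)] Every open crossing of $\La_r\setminus\La_{r/2}$ is connected within $\La_r\setminus\La_{r/3}$ to at least $cr/\rho$ circuits $\gamma_x$ whose cells lie in $\La_r\setminus\La_{r/3}$.
\item[(ii)] A given circuit of scale $r$, declared open, is connected to at least $cr/\rho$ circuits $\gamma_x$ whose cells lie inside it.
\end{enumerate}
\end{lemma}

\begin{proof}
A crossing as in (i) traverses one of four rectangles in the short direction, and it is enough to consider $[r/2,3r/4]\times[-3r/4,3r/4]$. Let $\lambda_1$ be the lowest open left--right crossing of this rectangle, and let $\lambda_{j+1}$ be the lowest one strictly above $\lambda_j$. Every open left--right crossing meets some $\lambda_j$. By (P1) and the BK inequality, $\lambda_j$ exists with probability at most $(1-c)^j$.

Condition on $\lambda_j=\lambda$. This reveals nothing about the set $D$ of sites above $\lambda$ in the strip $[r/2,3r/4]\times\IR$. In every sixth column of cells, staying $16\rho$ away from the sides of the strip, select the cell just above the highest one that meets $\lambda$. This gives at least $cr/\rho$ cells in $D$, whose squares $\La_{15\rho}(x)$ are disjoint and lie in the strip. In an auxiliary configuration, obtained by resampling all sites outside $D$, the corresponding events $G_x$ are independent and have probability at least $c$.

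Since $\lambda$ meets $\La_{9\rho}(x)$ and leaves $\La_{15\rho}(x)$, it meets any outer circuit around $x$. On $G_x$, there is thus an auxiliary open path in $\La_{15\rho}(x)$ from $\gamma_x$ to $\lambda$. Until it first hits $\lambda$, this path lies in $D$, and so is open in the original configuration. A binomial tail bound and a sum over $j$ prove (i).

For (ii), let $D$ be the interior of the given circuit. In every sixth row of cells within distance $r/2$ of its centre, move to the right from the centre line, and select the last cell before the circuit is met. Then argue as before.
\end{proof}

\begin{lemma}\label{diff}
For $0<p<1$, $1\le r\le L$ and $l\ge0$, and for any circuit $\gamma$ of scale $r$,
\[
 \sup_n\bigl|\Delta^l\,\IP_p(W=n,A_r)\bigr|\le\frac{C_l\,\alpha_1(r)}{s(r)^{l+1}},\qquad
 \sup_n\bigl|\Delta^l\,\IP_p(X_\gamma=n)\bigr|\le\frac{C_l}{s(r)^{l+1}} .
\]
\end{lemma}

\begin{proof}
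We may assume that $1/4\le p\le3/4$, since otherwise $r$ is bounded. By \eqref{fourier}, the first bound follows if we show that
\begin{equation}\label{cf}
 \bigl|\IE_p[e^{itW};A_r,\,W<\infty]\bigr|\le C\alpha_1(r)\exp\bigl\{-c(|t|s(r))^{1/2}\bigr\},\qquad0<|t|\le\pi .
\end{equation}
If $|t|s(\rho_0)\le c_1$, choose $\rho\ge\rho_0$ with $c_1/4\le|t|s(\rho)\le c_1$, which is possible because $s(2\rho)\le4s(\rho)$. Otherwise, take $\rho=\rho_0$. In either case $|t|s(\rho)\le C$, and $|\IE_pe^{itX_{\gamma'}}|\le1-c$ for every circuit $\gamma'$ of scale $\rho$. In the first case, the latter bound comes from Lemma~\ref{one}(i). In the second, $|t|$ is bounded below, and $X_{\gamma'}$ takes each of the values $0$ and $1$ with probability at least $c$.

If $\rho>r/1000$, then $|t|s(r)\le C$, and \eqref{cf} follows from (P2). If not, let $J$ consist of the cells in $\La_r\setminus\La_{r/3}$. The events $A_r$ and $\{W<\infty\}$ belong to $\cF_J$, so \eqref{decomp} bounds the left side of \eqref{cf} by $\IE_p[(1-c)^{|I|};A_r]$. The event in Lemma~\ref{many}(i) is independent of $A_{r/4}$, so this is at most $C\alpha_1(r)e^{-cr/\rho}$. Finally, $|t|s(r)\le Cs(r)/s(\rho)\le C(r/\rho)^2$, which gives \eqref{cf}. The bound for $X_\gamma$ follows in the same way from Lemma~\ref{many}(ii).
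\end{proof}

\begin{proof}[Proof of Proposition~\ref{smooth}]
We may assume that $n$ is large. Put $r^*:=r_n\wedge L$, and split the event $\{W=m\}$, for $m\ge n$, according to the events $A_{r^*}$ and $A_r\setminus A_{2r}$, where $r=2^{-j}r^*\ge1$ and $j\ge1$. Let $u_r(m)$ be the probability that $W=m$ and that the event with index $r\le r^*$ occurs. By Lemma~\ref{diff},
\[
 \|\Delta^{l+1}u_r\|_\infty\le C_l\,\alpha_1(r)s(r)^{-l-2}.
\]
Also, for every $K\ge1$,
\[
 \sum_{m\ge n}u_r(m)\le C_K\,\alpha_1(r)\bigl(s(r)/n\bigr)^K .
\]
Indeed, for $r<r^*$ this follows from Markov's inequality and the second bound of Lemma~\ref{moments}, for $r=r^*=L$ from the third bound, and for $r=r^*=r_n$ from (P2). Lemma~\ref{LK} now shows that, for every $K$,
\[
 |\Delta^lu_r(n)|\le C_{K,l}\,\alpha_1(r)\,n^{-l-1}\bigl(s(r)/n\bigr)^K .
\]
For $K\ge1$, the sum of these bounds over $r$ is at most a constant multiple of the term with $r=r^*$. Writing $y:=r_n/r^*\ge1$, we have $\alpha_1(r^*)\le Cya_n$ and $s(r^*)/n\le C/y$, while $|p-1/2|\le Cyw_n$ by (P3). The choice $K=k+1$ completes the proof.
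\end{proof}

\subsection{Analyticity in the critical window}

As in \citet{AB1987}, we colour each site green with probability $1-e^{-h}$, independently of everything else. Then $M(p,h)$ is the probability that $\cC$ contains a green site. Call a point $x$ \emph{bare} at scale $r$ if some open crossing of $\La_r(x)\setminus\La_{r/2}(x)$ is not connected within $\La_r(x)$ to any green site.

\begin{lemma}\label{bare}
For each $\eps>0$, there is a $T\ge1$ such that, for all large $r\le L$ and all $h\ge T/s(r)$, any given point is bare with probability at most $\eps$.
\end{lemma}

\begin{proof}
Centre the construction of Section~\ref{sec:smooth} at the given point, with $\rho=\eta r$, and let $J$ consist of the cells in $\La_r$. Put $T:=\eta^{-2}$, so that $hs(\rho)\ge1$. Connection within $\La_r$ divides the circuits $\gamma_x$ into at most $\eta^{-2}$ classes, which are $\cF_J$-measurable. Given $\cF_J$, each circuit is independently connected to a green site in its interior with probability at least $c$, by Lemma~\ref{one}(ii). In view of Lemma~\ref{many}(i), the point is bare with probability at most $Ce^{-c/\eta}+\eta^{-2}(1-c)^{c/\eta}$. Now take $\eta$ small.
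\end{proof}

Regard two points of $\IZ^2$ as adjacent if they are at distance one. There is an absolute constant $C_0$ such that at most $C_0^N$ connected sets of $N$ points contain a given point. Fix $\eps_0>0$ with
\begin{equation}\label{eps0}
 e^2C_0\,\eps_0^{1/9}\le1/2,
\end{equation}
and take the corresponding $T$ from Lemma~\ref{bare}. Until the end of Section~\ref{sec:conv}, we put $R:=r_{T/h}$, so that $T\le hs(R)\to T$ as $h\downarrow0$. If $R\le L$ and $h$ is small, then $N$ given points of $R\IZ^2$ are all bare at scale $R$ with probability at most $\eps_0^{N/9}$, because points at distance at least $3R$ give independent events.

\begin{lemma}\label{analytic}
For small $h$, the function $M(\cdot,h)$ extends analytically to the complex disc $|p-1/2|<c\,w(R)$, and is bounded there by $C\alpha_1(R)$.
\end{lemma}

To prove this, we need to bound the probability that $k$ sites are jointly pivotal, with constants that grow only exponentially in $k$. We use families of disjoint annuli, as do \citet{GPS2010} for the Fourier spectrum and \citet{Kiss2014} for one-arm events. The count in the next lemma is akin to that for the well-separated pair decomposition of \citet{CK1995}.

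Let $x_0,\dots,x_m$ be points of the plane, and let $d_0,\dots,d_m$ satisfy $d_i\le|x_i-x_{i'}|$ for $i'<i$. Consider the pairs $(i,j)$ with $j\ge3$ and $2^{j+3}\le d_i$. Call such a pair \emph{clean} if none of the points has its distance from $x_i$ in the interval $(2^{j-3},2^{j+3})$, and associate with it the annulus $\La_{2^{j+1}}(x_i)\setminus\La_{2^j}(x_i)$.

\begin{lemma}\label{annuli}
The annuli of clean pairs with different values of $i$ are at distance greater than $2$. The number of pairs that are not clean is at most $C(m+1)$.
\end{lemma}

\begin{proof}
Suppose that the annuli of clean pairs $(i,j)$ and $(i',j')$, with $i\ne i'$ and $j'\le j$, are within distance $2$. Then $|x_i-x_{i'}|<2^{j+3}$, and hence $|x_i-x_{i'}|\le2^{j-3}$. This forces $j'\ge j-1$. Both $d_i$ and $d_{i'}$ then exceed $|x_i-x_{i'}|$, a contradiction.

Let $N(u)$ be the largest size of a $u$-separated subset of the points, and let $e_j$ be the number of pairs $(i,j)$ that are not clean. The corresponding points $x_i$ are $2^{j+3}$-separated, so we can select at least $ce_j$ of them that are $2^{j+7}$-separated. Each selected $x_i$ has a partner at a distance in $(2^{j-3},2^{j+3})$. Take a $2^{j+6}$-separated subset $P$ of largest size. At most one point of $P$ is within distance $2^{j+4}$ of $x_i$, so either $x_i$ or its partner is at distance at least $2^{j-4}$ from $P$. Adding these points to $P$ shows that
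\[
 N(2^{j-4})\ge N(2^{j+6})+ce_j .
\]
The sum over $j$ telescopes, giving $c\sum_je_j\le10(m+1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{analytic}]
Force the origin to be open, and let $f$ be the indicator that its cluster contains a green site, so that $M(p,h)=p\,\IE_pf$. For a finite set $S$ of other sites, let $\nabla_Sf$ be the iterated difference of $f$ with respect to their states. Then $|\nabla_Sf|\le2^{|S|}$. If the parameter is $p$ in a finite set $V$ and $1/2$ elsewhere, the expectation of $f$ is
\begin{equation}\label{taylor}
 \sum_{S\subset V\setminus\{0\}}(p-1/2)^{|S|}\,\IE_{1/2}\nabla_Sf .
\end{equation}
This expectation tends to $\IE_pf$ as $V$ exhausts the lattice, because each event $\{W=m\}$ depends on finitely many sites and $e^{-hm}$ is summable. By Lemma~\ref{moments}, the term $S=\emptyset$ is at most $2\alpha_1(R)+2h\IE_{1/2}|\cC\cap\La_R|\le C\alpha_1(R)$. It is therefore enough to prove that
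\begin{equation}\label{pivotal}
 \sum_{|S|=k}\IP_{1/2}(\nabla_Sf\ne0)\le\alpha_1(R)\bigl(C/w(R)\bigr)^k,\qquad k\ge1 .
\end{equation}

Suppose that $\nabla_Sf\ne0$. For each $v\in S$, the other sites of $S$ can then be given states that make $v$ pivotal. With these states, and with $v$ closed, the cluster of the origin contains no green site, but contains a path $\xi_v$ from $0$ to a neighbour of $v$. Opening $v$ connects the origin to a green site $u(v)$, which may be $v$ itself. We draw two consequences.

\medskip\noindent\textbf{Large scales.}
Let $\cA$ be the set of $x\in R\IZ^2$ for which $\La_{R/2}(x)$ meets one of the paths $\xi_v$. It is connected and contains $0$. If $x\in\cA$ is at distance greater than $10R$ from $S\cup\{0\}$, then $x$ is bare. At most $Ck$ points of $\cA$ are exempt. For given $S$ and $\cA$, with $|\cA|=N$, this requirement has probability at most $C^k\eps_0^{N/9}$.

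\medskip\noindent\textbf{Small scales.}
Let $U:=\{u(v)\colon v\in S,\ |u(v)-v|\le2R\}$ and $m:=|U|\le k$. Make a list $x_0,\dots,x_{m+k}$ consisting of the origin, then $U$ in any order, and then $S$ in any order. For $i\ge1$, put
\[
 d_i:=R\wedge\min_{i'<i}|x_i-x_{i'}| .
\]
Put $d_0:=R$ if $A_R$ occurs when all of $S$ is open. Otherwise, all the sites $v$ and $u(v)$ lie in $\La_R$, so that $m\ge1$, and we put $d_0:=d_1$.

For each $i$, merge the annuli of consecutive clean pairs $(i,j)$ into maximal annuli. These contain no listed point, so they are unaffected by the states of $S$. If $i\le m$, each of them is crossed by an open arm, since the sites of $U$ are connected to the origin when $S$ is open. If $i>m$ and $x_i=v$, then $0$ and $u(v)$ are both at distance at least $d_i$ from $v$. Each annulus is then crossed by two distinct open clusters, and hence by four alternating arms.

By Lemma~\ref{annuli}, all these arm events are independent. If $n_i$ pairs $(i,j)$ are not clean, there are at most $n_i+1$ maximal annuli around $x_i$. By (P2) and (P4), the product of their probabilities is at most $C^{n_i+1}\alpha_1(d_i)$ for $i\le m$, and at most $C^{n_i+1}\alpha_4(d_i)$ for $i>m$. Moreover, $\sum_in_i\le Ck$.

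\medskip\noindent\textbf{Summation.}
For given $S$, $\cA$ and $U$, the bareness requirement, the arm events and the colours of $U$ are independent. Allowing for both choices of $d_0$, the probability that all the requirements are met is at most
\begin{equation}\label{weight}
 C^k\,\eps_0^{N/9}\,\alpha_1(d^*)\prod_{i=1}^mh\alpha_1(d_i)\prod_{i=m+1}^{m+k}\alpha_4(d_i),
\end{equation}
where $d^*:=d_1$ if $m\ge1$, and $d^*:=R$ if $m=0$. This holds for every ordering. We may thus sum over ordered lists and divide by $m!\,k!$.

For fixed $\cA$, each listed point ranges over at most $CNR^2$ sites. Whatever the earlier points are, (P4) gives
\[
 \sum_{x_i}\alpha_4(d_i)\le\frac{C(N+k)}{w(R)},\qquad
 \sum_{x_i}h\alpha_1(d_i)\le C(N+k),\qquad
 \sum_{x_1}h\alpha_1(d_1)^2\le CN\alpha_1(R).
\]
Sum \eqref{weight} over the points in reverse order, and then over $m$ and $\cA$. The left side of \eqref{pivotal} is at most
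\[
 \alpha_1(R)\Bigl(\frac C{w(R)}\Bigr)^k\sum_{N\ge1}\bigl(C_0\eps_0^{1/9}\bigr)^N\sum_{m=0}^k\frac{(N+k)^m}{m!}\,\frac{(N+k)^k}{k!}.
\]
Each of the last two fractions is at most $e^{N+k}$, so \eqref{pivotal} follows from \eqref{eps0}.
\end{proof}

\subsection{Convergence in the critical window}\label{sec:conv}

Fix a real $z$, and let $\IP:=\IP_{p_R}$, with $p_R$ as in (P5). We take $|z|$ small enough that $R\le L(p_R)$ for all large $R$, as (P3) allows. In the next two lemmas, the lattice is scaled by $1/R$.

We first pass from quads to connections between squares. The use of six arms for such a purpose is familiar from \citet{GPS2013}. Write $U^\eta$ for the closed $\eta$-neighbourhood of $U$.

\begin{lemma}\label{boxes}
Let $(U_i,V_i)$ be finitely many pairs of disjoint sets, where $U_i$ is a closed square and $V_i$ is a closed square or the complement of an open square. For every $\eta>0$,
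\[
 \limsup_{R\to\infty}\IP(U_i\con V_i\text{ for all }i)\le\liminf_{R\to\infty}\IP(U_i^\eta\con V_i^\eta\text{ for all }i).
\]
\end{lemma}

\begin{proof}
Consider one pair $(U,V)$, and assume without loss of generality that $U^\eta$ and $V^\eta$ are disjoint. Let $\mathcal O$ be the open set of quads whose left and right sides lie in the interiors of $U^\eta$ and $V^\eta$. A crossing of any of them implies that $U^\eta\con V^\eta$. We show that, for each $\eps>0$, there is a finite subset of $\mathcal O$ with the following property: for large $R$, except on an event of probability $\eps$, the connection $U\con V$ implies that a member of the subset is crossed. The lemma then follows from (P5) and the portmanteau theorem, applied to the closed event defined by the finite subsets and to the open event defined by the sets $\mathcal O$.

Put $\kappa:=(\eta\wedge1)/100$. Define the \emph{cost} of a path to be the smallest number of consecutive blocks of sites, each of diameter at most $\kappa$, into which it can be cut. On $\{U\con V\}$, let $\xi$ be an open path from $U$ to $V$ of least cost. Erasing loops does not increase the cost, so we take $\xi$ to be self-avoiding.

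We claim that the cost of $\xi$ is tight. If $U\con V$, but not within a large square $\La_\ell$, then arms of both colours join a fixed square to $\partial\La_\ell$. One of the colours has density at most $1/2$, so this is unlikely when $\ell$ is large. Cover $\La_\ell$ by finitely many squares $\La_{\kappa/8}(y)$, and consider the open clusters of the restrictions to $\La_{\kappa/2}(y)$ that join $\La_{\kappa/8}(y)$ to $\partial\La_{\kappa/3}(y)$. Their total number has bounded expectation, by (P1) and the BK inequality. They cover any open path from $U$ to $V$ in $\La_\ell$, and such a path can be rerouted so as to use each of them for at most one block. This proves the claim. Hence, except with probability $\eps/2$, the path $\xi$ lies in a fixed square $\La_{\ell'}$.

By (P2) and a union bound over $O(\delta^{-2})$ squares, we can choose $\delta<\kappa/100$ so that, except with probability $\eps/2$, no annulus $\La_{\kappa/3}(x)\setminus\La_{6\delta}(x)$ with $x\in\La_{\ell'}$ has four disjoint open arms and two closed arms. Off the exceptional events, we have the following property.
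\begin{itemize}
\item[$(*)$] If two sites $x,y$ of $\xi$ are within $5\delta$ of each other, and at distance at least $\kappa$ from $U\cup V$, then the part of $\xi$ between them has diameter at most $4\kappa$.
\end{itemize}
Otherwise, that part contains two complete blocks. By minimality of the cost, $x$ and $y$ are then not connected within $\La_{\kappa/2}(x)$. The path supplies four disjoint open arms, and the two local clusters are separated by two closed arms, which has been excluded.

Now tile the plane by hexagons of diameter $\delta$. Let $U'$ and $V'$ be the unions of the tiles that meet $U^{\eta/2}$ and $V^{\eta/2}$. Viewing $\xi$ as a curve, take a subarc $\xi'$ that joins $U'$ to $V'$ and otherwise avoids them. Let $P$ be the union of the remaining tiles that meet $\xi'$; it is connected.

Take any closed curve in $P$. Approximate it by sites of $\xi$ with successive distances at most $5\delta$, and join these along $\xi$. By $(*)$, the resulting loop stays within $5\kappa$ of the curve, and so has the same winding number about each point of $U\cup V$. It runs along a simple arc, so this winding number is zero.

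Filling in the holes of $P$ therefore gives a closed Jordan domain that contains $\xi'$ and avoids the interiors of $U'$ and $V'$. The endpoints of $\xi'$ lie on two tile edges of its boundary. With these edges as left and right sides, we obtain a crossed quad in $\mathcal O$. There are only finitely many possibilities for the domain and the edges.
\end{proof}

At $p=1/2$, the next lemma is due to \citet{Camia2024}. We use the coupling through open circuits from that paper, which has its origins in \citet{Kesten1986} and \citet{GPS2013}.

\begin{lemma}\label{kpoint}
Let $k\ge1$, let $y_0=0,y_1,\dots,y_k$ be distinct points, and let $v_i$ be a site nearest to $y_i$. Then
$\alpha_1(R)^{-k-1}\,\IP(v_0\con v_i\text{ for all }i)$ converges as $R\to\infty$.
\end{lemma}

\begin{proof}
Take $\beta<1$ so small that the squares $\La_{2\beta}(y_i)$ are disjoint, and let $\eps<\beta/10$. Define
\[
 H_1:=\{v_0\con v_i\text{ for }1\le i\le k\},\qquad E_1:=\{v_i\con\partial\La_{\beta-\eps}(y_i)\text{ for }0\le i\le k\},
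\]
and define $H_2$ and $E_2$ by replacing each $v_i$ by $\La_\eps(y_i)$. Then $H_j\subset E_j$. By Lemma~\ref{boxes} and monotonicity in $\eps$, both $\IP(H_2)$ and $\IP(E_2)$ converge for all but countably many $\eps$. The second limit is positive by (P2), so $\IP(H_2\,|\,E_2)$ converges for these $\eps$. We claim that
\begin{equation}\label{couple}
 \bigl|\IP(H_1\,|\,E_1)-\IP(H_2\,|\,E_2)\bigr|\le C_k(\eps/\beta)^c .
\end{equation}

Sample configurations $\omega$, $\omega_1$ and $\omega_2$ from $\IP$, $\IP(\cdot\,|\,E_1)$ and $\IP(\cdot\,|\,E_2)$, one site at a time, with a common uniform random variable at each site. By the Harris inequality, the conditional probability that the next site is open in $\omega_j$ is always at least $p_R$. Hence $\omega\le\omega_1$ and $\omega\le\omega_2$. Explore outwards from each $\La_{2\eps}(y_i)$, until the innermost $\omega$-open circuit surrounding it, and the interior of that circuit, have been revealed. By (P1), these circuits lie in the squares $\La_{\beta/2}(y_i)$, except with probability $C_k(\eps/\beta)^c$.

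The circuits are open in both $\omega_j$, and each is already connected in $\omega_j$ to the site or square at its centre, as $E_j$ requires. The unrevealed parts of $\omega_1$ and $\omega_2$ therefore have the same conditional law, namely that of $\IP$ given that each circuit is connected to its $\partial\La_{\beta-\eps}(y_i)$. Both events $H_j$ now say that the circuits are connected to each other. This proves \eqref{couple}.

The sequence in the statement is bounded, by \eqref{points}, and is the product of $\IP(H_1\,|\,E_1)$ and $\alpha_1(R)^{-k-1}\IP(E_1)$. Since $(p_R-1/2)/w(\beta R)\to z\beta^{3/4}$, Lemma~\ref{kesten} and (P4) show that
\[
 \limsup_{R\to\infty}\Bigl|(\beta-\eps)^{5(k+1)/48}\,\frac{\IP(E_1)}{\alpha_1(R)^{k+1}}-1\Bigr|\longrightarrow0\qquad\text{as }\beta\to0,
\]
uniformly in $\eps<\beta/10$. Choosing first $\beta$ and then $\eps$ small, we see from \eqref{couple} that the upper and lower limits of the sequence agree.
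\end{proof}

\begin{proof}[Proof of Proposition~\ref{global}]
Return to the unscaled lattice, and put $W_K:=|\cC\cap\La_{KR}|$. Up to a constant factor and a negligible boundary correction, $\alpha_1(R)^{-1}\IE(W_K/s(R))^k$ is the integral of the sequence in Lemma~\ref{kpoint} over $y_1,\dots,y_k\in\La_K$. By \eqref{points}, the integrand is at most
\[
 C_{k,K}\sum_\psi\prod_{i=0}^k|y_i-y_{\psi(i)}|^{-1/2}.
\]
This function is locally integrable in $y_0,\dots,y_k$, by the calculation following \eqref{points}. It is translation invariant, and so is also locally integrable when $y_0=0$. Hence the normalized moments converge for every $k\ge1$. By Lemma~\ref{moments}, their limits are at most $(C_Kk)^k$.

By the method of moments, the finite measures $\alpha_1(R)^{-1}x\,\IP(W_K/s(R)\in dx)$ converge weakly on $[0,\infty)$. Integrating $(1-e^{-Tx})/x$, and recalling that $hs(R)\to T$, we find that $\alpha_1(R)^{-1}\IE(1-e^{-hW_K})$ converges as $h\downarrow0$.

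Next, $M(p_R,h)-\IE(1-e^{-hW_K})$ is non-negative, and is at most the probability that $A_{KR}$ occurs while $\cC\cap\La_{KR}$ has no green site. On this event $A_R$ occurs, and a connected set of at least $K-C$ bare points of $R\IZ^2$, all of norm at least $3R$, starts at norm $3R$. By independence and \eqref{eps0}, this has probability at most $C2^{-K}\alpha_1(R)$. Letting $K\to\infty$ shows that $M(p_R,h)/\alpha_1(R)$ converges.

By Lemma~\ref{analytic}, the functions $z\mapsto M(1/2+zw(R),h)/\alpha_1(R)$ are analytic and uniformly bounded on a fixed disc, and hence are locally equicontinuous. We have thus proved that they converge for every small real $z$. By Vitali's theorem, they converge locally uniformly to an analytic function. The proposition follows, because $\alpha_1(R)\sim T^{-b}a_{1/h}$ and $w(R)\sim T^{-\sigma}w_{1/h}$.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{main}}

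We first give the lower bound that will make $F$ positive. The idea of steering the volume of a cluster with independent pieces appears in \citet{BC2012}. Lemma~\ref{diff} allows us to reach an exact value.

\begin{lemma}\label{lower}
For each real $z$, $\liminf_{n\to\infty}na_n^{-1}\IP_{1/2+zw_n}(W=n)>0$.
\end{lemma}

\begin{proof}
Let $N$ be even, let $\rho\le L$ be large, and write $s:=s(\rho)$. Put $x_i:=(6\rho i,0)$ for $0\le i\le N$, and let $J$ consist of the cells at $x_1,\dots,x_N$. Let $D$ be the event that a closed circuit in $\bigcup_i\La_{17\rho}(x_i)$ surrounds $\bigcup_i\La_{16\rho}(x_i)$, and put
\[
 E:=A_{15\rho}\cap G_{x_0}\cap\dots\cap G_{x_N}\cap D .
\]
Then $\IP(E)\ge c_N\alpha_1(\rho)$. Also $E\in\cF_J$, since the annuli containing the outer circuits avoid the squares $\La_{2\rho}(x_i)$. On $E$, the cluster $\cC$ contains every $\gamma_{x_i}$ and lies in $\bigcup_i\La_{17\rho}(x_i)$.

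For a site $v$, let $G'$ be the intersection of those $G_{x_i}$ for which $\La_{15\rho}(x_i)$ avoids $\La_{16\rho}\cup\La_{2\rho}(v)$. Only boundedly many are omitted, so the Harris inequality gives
\[
 \IP(v\in\cC,\,E)\le\IP\bigl(A_\rho(v)\cap A_{15\rho}\bigr)\IP(G')\IP(D),\qquad
 \IP(E)\ge c\,\alpha_1(\rho)\IP(G')\IP(D).
\]
Hence $\IP(v\in\cC\,|\,E)\le C\alpha_1(\rho\wedge|v|)^2/\alpha_1(\rho)$. Summing over $v$ yields $\IE[W\,|\,E]\le C_1Ns$, for an absolute constant $C_1$. The event $E':=E\cap\{\IE[W\,|\,\cF_J]\le2C_1Ns\}$ thus has probability at least $\IP(E)/2$.

Now choose $\rho$ so that $10C_1Ns\sim n$. By (P3) and (P4), we have $\rho\le L$ for large $n$, provided that $N$ is large enough in terms of $z$. Condition on $\cF_J$, and suppose that $E'$ occurs. We can select $N/2$ of the summands in \eqref{decomp}, say $X_1,\dots,X_{N/2}$, with means at most $4C_1s$. The remainder $Y:=W-\sum_iX_i$ is independent of them, and is at most $4C_1Ns$ with probability at least $1/2$. Fix such a value of $Y$.

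By Markov's inequality and Lemma~\ref{one}(ii), there is an absolute constant $C_2$ such that each $X_i$ falls in each of the intervals $[0,8C_1s]$ and $[40C_1s,C_2s]$ with probability at least $c$. By Lemma~\ref{diff} with $l=1$, each interval therefore contains an integer within distance $c_2s$ of which all the point probabilities of $X_i$ are at least $c/s$. Here $c_2>0$ is also absolute.

The sum of $Y$ and the lower integers is at most $8C_1Ns\le n$, while the sum of $Y$ and the upper integers is at least $20C_1Ns\ge n$. Switching one index at a time, we find a choice for which the sum is within $C_2s$ of $n$. If $N\ge8C_2/c_2$, the discrepancy can be shared among the $N/2$ variables, with shares at most $c_2s$ in absolute value, in at least $c_Ns^{N/2-1}$ ways. So $\IP(W=n\,|\,\cF_J)\ge c_N/s$ on $E'$, and $\IP(W=n)\ge c_N\alpha_1(\rho)/s\ge c_Na_n/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
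Define $F$ by \eqref{Fseries}. Since $|\phi_k|\le C^{k+1}$, Stirling's formula shows that $F$ is entire, with $|F(z)|\le C\exp(C|z|^{1/\sigma})$.

Let $n\to\infty$ through any sequence of real numbers, and let $p_n:=1/2+z_nw_n$, where $z_n\to z\in\IR$. Put
\[
 g_n(x):=na_n^{-1}\,\IP_{p_n}(W=\lceil nx\rceil),\qquad x>0 .
\]
By Proposition~\ref{smooth} with $l=0$,
\begin{equation}\label{dom}
 g_n(x)\le Cy^{-1}\max\{y^{-2b},y^{-b/2}\},\qquad y:=\lceil nx\rceil/n .
\end{equation}
By the case $l=1$, the jumps of $g_n$ are $O(1/n)$ on compact subsets of $(0,\infty)$. Every subsequence thus has a further subsequence along which $g_n$ converges locally uniformly to a continuous function $g$. Along it, \eqref{dom} and dominated convergence give
\begin{equation}\label{laplace}
 \frac{M(p_n,t'/n)-M(p_n,t/n)}{a_n}\longrightarrow\int_0^\infty g(x)\bigl(e^{-tx}-e^{-t'x}\bigr)\,dx,\qquad t,t'>0 .
\end{equation}
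On the other hand, $a_{n/t}\sim t^ba_n$ and $w_{n/t}\sim t^\sigma w_n$, so Proposition~\ref{global} gives
\begin{equation}\label{scaled}
 M(p_n,t/n)/a_n\longrightarrow t^b\,\Phi(zt^{-\sigma})
\end{equation}
whenever $|z|t^{-\sigma}<c_0$. Comparing the two limits and differentiating, we obtain, for all such $t$,
\[
 \int_0^\infty xg(x)e^{-tx}\,dx=\sum_{k\ge0}(b-k\sigma)\phi_kz^k\,t^{b-k\sigma-1}
 =\int_0^\infty x^{-b}F(zx^\sigma)e^{-tx}\,dx .
\]
Termwise integration in the last step is justified by absolute convergence. By the uniqueness of Laplace transforms,
\begin{equation}\label{density}
 g(x)=x^{-1-b}F(zx^\sigma).
\end{equation}
The whole sequence $g_n$ therefore converges to this function.

Taking $n$ to be an integer and $x=1$, we find that $na_n^{-1}\IP_{p_n}(W=n)\to F(z)$ whenever $z_n\to z$. This is locally uniform convergence in $z$. By Proposition~\ref{smooth}, both the normalized probabilities and their limit are at most $C_k(1+|z|)^{-k-1}$. This gives the weighted uniform convergence and the decay of $F$. Finally, $F>0$ on $\IR$ by Lemma~\ref{lower}.
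\end{proof}

\section{Proofs of applications}\label{sec4}

We keep the notation of the last proof, with $g$ given by \eqref{density}.

\subsection{The equation of state}

Let $z_n\to z\in\IR$ and $n=1/h$. Apply \eqref{laplace} with $t=1$, and with $t'$ so large that \eqref{scaled} holds at $t'$. This shows that $M(p_n,h)/a_n$ converges to a limit that depends only on $z$. Hence \eqref{eos} holds locally uniformly on $\IR$, and \eqref{scaled} extends to all $t>0$. By \eqref{laplace}, the function $t\mapsto t^b\Phi(\pm t^{-\sigma})$ is real analytic on $(0,\infty)$. So $\Phi$ is analytic away from the origin, and it is analytic at the origin by Proposition~\ref{global}. This proves Theorem~\ref{app1}.

\subsection{Critical amplitudes}

Take $n=n(p)$, so that $z=\pm1$. Then
\[
 \frac{\IE_p[W^k;W<\infty]}{a_nn^k}=\int_0^\infty\Bigl(\frac{\lceil nx\rceil}n\Bigr)^kg_n(x)\,dx .
\]
For $x\le1$, the integrand is controlled by \eqref{dom}. For $x>1$, we have $|p-1/2|/w_{\lceil nx\rceil}\ge cx^{1/3}$, so Proposition~\ref{smooth} gives $g_n(x)\le C_kx^{-k-2}$. The first assertion of Theorem~\ref{app2} follows by dominated convergence. For the second, take $k=1$, use the same $n$ on both sides of $1/2$, and substitute $y=x^\sigma$, noting that $(1-b)/\sigma-1=25/18$.

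\subsection{Sum rules}

We have
\[
 \theta(p)=M(p,h)-\sum_{m\ge1}\IP_p(W=m)(1-e^{-hm}).
\]
By \eqref{dom} and \eqref{scaled}, the ratio $\theta(p_n)/a_n$ therefore converges to
\[
 \Theta(z):=t^b\Phi(zt^{-\sigma})-\int_0^\infty x^{-1-b}F(zx^\sigma)(1-e^{-tx})\,dx,
\]
whatever the value of $t>0$. Since $\theta$ vanishes on $[0,1/2]$, we have $\Theta(z)=0$ for $z\le0$.

Subtract the formula for $\Theta(0)$ from that for $\Theta(z)$, and let $t\to\infty$. Because $\sigma>b$ and $\Phi$ is analytic at the origin, $t^b\{\Phi(zt^{-\sigma})-\Phi(0)\}\to0$. Because $F$ is analytic and bounded on $\IR$, the function $x^{-1-b}\{F(0)-F(zx^\sigma)\}$ is integrable on $(0,\infty)$. Hence
\[
 \Theta(z)=\int_0^\infty x^{-1-b}\bigl\{F(0)-F(zx^\sigma)\bigr\}\,dx .
\]
Taking $z=\pm1$ and $y=x^\sigma$ gives the two identities of Theorem~\ref{app3}, since $1+b/\sigma=41/36$. In the second of them, the integrand is positive for large $y$, so it must be negative somewhere. This completes the proof.

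\end{document}
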